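# Noether–Lefschetz loci do not escape to infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tayou and Tholozan proved that the Noether–Lefschetz loci of a weight two variation of Hodge structure equidistribute on compact subsets of the base. They conjectured that the same asymptotic holds on an entire quasi-projective base. We prove this for loci of bounded discriminant, for all Hodge numbers and all Picard ranks, with a power-saving error term. We also prove it for classes of a single norm $n$ when $h^{1,1}>2h^{2,0}$. On a compactification, the normalized loci converge to a Chern class of the extended Hodge bundle.

## 1. Introduction

Let $S$ be a smooth connected quasi-projective complex variety of dimension $d$. Let $\mathbb V=(V_{\mathbb Z},F^\bullet,Q)$ be a polarized integral variation of Hodge structure on $S$, of weight two and Hodge numbers $(q,p,q)$, with $p,q\ge1$. We take $Q$ integral and positive on real $(1,1)$-classes. Put
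$$r=p+2q,\qquad Q(v)=Q(v,v),\qquad \Delta=|\det Q|,$$
and let $\gamma$ be the top Chern form of $F^2$ for the Hodge metric.

Fix $1\le\rho\le p$. Consider the pairs $(s,\Lambda)$, where $\Lambda$ is a primitive rank $\rho$ lattice of Hodge classes at $s$ with discriminant at most $L$. By [CDK] they form a scheme finite over $S$. Locally it is defined by $\rho q$ equations, namely the vanishing of a basis of $\Lambda$ in $V_{\mathbb C}/F^1$.

Let $Z_\rho(L)$ be the push-forward to $S$ of the sum of its components of codimension $\rho q$, with their multiplicities. Define a cycle $Z(n)$ of codimension $q$ in the same way from the pairs $(s,v)$, where $v$ is an integral Hodge class with $Q(v)=n$.

### Previous results

Tayou and Tholozan found the asymptotics of these cycles on relatively compact subsets of $S$, both for bounded discriminant and for fixed Gram matrix [TT, Theorems 1.6, 1.7]. This gives their degrees when $S$ is projective. They conjectured the same estimate for quasi-projective $S$ [TT, Remark 1.13].

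Tayou [T] had settled the case $q=\rho=1$, and García [G] described the boundary terms of the generating series in that case. See [GT, §5] for the state of the modular approach when $q>1$.

Urbanik [U] asked for the growth of the degrees of Hodge loci and proved global upper bounds. For the locus of classes of norm $n$, his general bound is a power of $n$ whose exponent is quadratic in $r$. For surfaces in $\mathbb P^3$ and $n=u\nu^2$ with $u$ fixed, he proves an upper bound of order $\nu^{r+2q-2}$ and, for odd $\nu$, a lower bound of order $\nu^{r-2}$.

To my knowledge, no general global asymptotic was known for $q\ge2$ or $\rho\ge2$.

### New results

Let $\mathcal M$ be the cone of Minkowski-reduced positive definite $\rho\times\rho$ matrices. With $\mathbb R^r$ Euclidean, put
$$\kappa_\rho^*=\frac{\operatorname{vol}\{\mathbf u\in(\mathbb R^r)^\rho:\operatorname{Gram}\mathbf u\in\mathcal M,\ \det\operatorname{Gram}\mathbf u\le1\}}{2\Delta^{\rho/2}},\qquad \kappa_\rho=\frac{\kappa^*_\rho}{\zeta(r)\cdots\zeta(r-\rho+1)}.$$

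**Theorem 1.** *If $d=\rho q$, then*
$$\deg Z_\rho(L)=\kappa_\rho L^{r/2}\int_S\gamma^\rho+O\big(L^{r/2-1/(7\rho)}\big).$$

For $r\ge 5$, let $\mathfrak S(n)$ be the singular series of the equation $Q(v)=n$ on $V_{\mathbb Z}$. It is bounded, and it is bounded away from zero on the integers primitively represented by $V_{\mathbb Z}$. Put
$$\lambda(n)=\frac{\pi^{r/2}}{\Gamma(r/2)\sqrt\Delta}\,\mathfrak S(n)\,n^{r/2-1}.$$

**Theorem 2.** *If $d=q$ and $p>2q$, then $\deg Z(n)=\lambda(n)\int_S\gamma+o(n^{r/2-1})$.*

Both theorems also hold if isolated pairs are counted without multiplicity.

**Theorem 3.** *Let $d\ge\rho q$. Suppose $S=X\setminus D$, with $X$ smooth projective, $D$ a simple normal crossing divisor, and unipotent local monodromy. Let $\overline F{}^2$ be the canonical extension of $F^2$. Then $L^{-r/2}[\overline{Z_\rho(L)}]\to\kappa_\rho\gamma^\rho$ as currents on $X$, and*
$$L^{-r/2}\,[\overline{Z_\rho(L)}]\longrightarrow\kappa_\rho\,c_q(\overline F{}^2)^\rho\quad\text{in }H^{2\rho q}(X,\mathbb R).$$
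*If $p>2q$, then likewise $\lambda(n)^{-1}[\overline{Z(n)}]$ tends to $\gamma$ and to $c_q(\overline F{}^2)$, as $n\to\infty$ through primitively represented integers.*

**Corollary 4.** *For the primitive cohomology of smooth surfaces of degree $m\ge4$ in $\mathbb P^3$, the degree of $Z(n)$ in the projective space of surfaces is $c_m\lambda(n)+o(n^{r/2-1})$, with $c_m>0$. The whole reduced locus of classes of norm $n$, including its excess components, has degree $O(n^{r/2-1})$.*

Thus Urbanik's lower bound has the correct order. We also obtain a quantitative form of the finiteness theorem of [BGST].

**Theorem 5.** *Let $\mathbb V$ have any even weight and rank $r$, and let $C$ be its Weil operator. The set of integral pairs $(s,v)$ with $C_sv=v$ and $Q(v)\le L$ has $O(L^{r/2}(\log L)^r)$ connected components.*

We do not treat the fixed Gram matrix form of the conjecture when $\rho\ge2$ or $p\le2q$.

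### Method

Our cusp estimate resembles the proof of the Gauss–Bonnet–Chern theorem of Lu and Douglas [LD]. They cover infinity by finitely many regions and, on each, make a singular change of frame that renders the Hodge metric bounded. Their key step is to control a comparison object in that same frame, so that the boundary error is bounded by a Poincaré volume.

Their comparison object is a smooth connection. Ours is the integral lattice. We show that the region $y\ge Y$, whose Poincaré volume is $O(1/Y)$, carries a proportion $O(1/Y)$ of the Hodge classes, up to logarithms. Their original argument then identifies the limit class.

## 2. Hodge theory at infinity

We write $A\ll B$ or $B\gg A$ for $A=O(B)$, and $A\asymp B$ if both bounds hold. "Definable" refers to the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$. All auxiliary definable sets below belong to fixed definable families, so the bounds given by o-minimality are uniform in their parameters.

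Let $V^\pm(s)\subset V_{\mathbb R}$ be the $\pm1$-eigenspaces of $C_s$. The Hodge inner product is $h(u,v)=Q(u,Cv)$, and $\|v\|^2=Q(v^+)-Q(v^-)$. In weight two, $V^+=H^{1,1}_{\mathbb R}$.

A finite étale cover multiplies our degrees and integrals by the same number. We may therefore assume that $S$ has a normal crossing compactification with unipotent local monodromy. Put
$$\mathfrak F=\{x+iy\in\mathbb C^d:|x_j|\le\tfrac12,\ y_j\ge1\},\qquad \mathfrak F^+=\{|x_j|<1,\ y_j>\tfrac12\},\qquad y(z)=\max_j y_j.$$
Finitely many images of $\mathfrak F$ under maps $z\mapsto(e^{2\pi iz_j})$ into punctured coordinate polydiscs cover $S$. In directions that do not meet the boundary, one moves the puncture away from the point to be covered. We trivialize the local system on $\mathfrak F^+$ and use four known facts.

**(F1)** The Hodge filtration and $C_z$ are definable on $\mathfrak F^+$. This follows from the nilpotent orbit theorem [S]; see [BKT, §4].

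**(F2)** The Higgs field satisfies $\|\theta(\partial/\partial z_j)\|\ll1/y_j$, by the distance-decreasing property of period maps [S, §3]. So the curvature of $F^2$ is Poincaré bounded. If $d=\rho q$, it follows that
$$\int_{\mathfrak F\cap\{y(z)\ge Y\}}\gamma^\rho\ll1/Y.\tag{1}$$

**(F3)** In weight two, $y(z)^{-1}|v|\ll\|v\|_z\ll y(z)|v|$ on $\mathfrak F$, for any fixed norm $|\cdot|$. Indeed, on $y_1\ge\dots\ge y_d\ge y_{d+1}=1$, the estimate [CKS, Theorem 5.21] bounds flat vectors by products $\prod(y_j/y_{j+1})^{l_j/2}$ with $l_j\le2$. The lower bound follows by duality.

**(F4)** The set $\mathfrak F$ is a finite union of definable sets, on each of which there is a basis $e_1,\dots,e_r$ of $V_{\mathbb Q}$ with the following properties. Write $v=\sum v_ie_i$, $a_i=\|e_i\|_z$ and $i'=r+1-i$, and let $w$ be the Witt index of $V_{\mathbb Q}$.

- (a) $V_{\mathbb Z}\subset\bigoplus\mathbb Ze_i$, and for some positive integer $M$ and integral anisotropic form $Q_0$,
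$$MQ(v)=\sum_{i\le w}v_iv_{i'}+Q_0(v_{w+1},\dots,v_{r-w}).$$
- (b) $\|v\|_z^2\asymp\sum a_i^2v_i^2$ and $|h(e_i,e_j)|\ll\min(a_i,a_j)^2$.
- (c) $a_{i+1}\ll a_i$ and $a_ia_{i'}\asymp1$. Also $a_i\asymp1$ for $w<i\le r-w$.

This is the theorem that the $C_z$ lie in finitely many Siegel sets [BKT, Theorem 1.5], written out for the orthogonal group (see [BGST, §3]). Take a Witt basis adapted to the isotropic flag of a Siegel set. Then $\|v\|_z=|a\omega v|_0$, where $\omega$ lies in a compact subset of the stabilizer of the flag, $a$ lies in a translate of the positive chamber of the diagonal torus, and the weight spaces of that torus are orthogonal for $|\cdot|_0$. This gives (b) and (c), after possibly exchanging $e_w$ and $e_{w+1}$ when $r=2w$. Rescaling the basis gives (a).

Facts (F1) and (F4) hold in every even weight. We partition $S$ into finitely many definable *pieces*, each identified with a subset of $\mathfrak F$ on which one basis satisfies (F4). It suffices to count on a single piece $\mathcal P$.

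## 3. The lattice in the singular frame

For $R\ge1$, define the truncated side lengths
$$b_i=b_i(z,R)=\max\big(1,\min(R/a_i,R^2)\big).$$
By (F4c), $b_ib_{i'}\asymp R^2$ and $\prod_i b_i\asymp R^r$. Also $b_i\gg R$ for $i>w$.

The next lemma quantifies the mechanism behind the Siegel set arguments of [BGST] and [U]. It holds in every even weight.

**Lemma 3.1.** *Let $z\in\mathcal P$ and $v\in V^+(z)$.*

1. *If $v_1=\dots=v_k=0$, where $0\le k\le w$, then $|v_i|\ll\|v\|\min(1/a_i,a_{k+1})$ for all $i$.*
2. *If $v$ is integral and $\|v\|\le R$, then $|v_i|\ll b_i$ for all $i$.*

*Proof.* By (F4b), $|v_i|\ll\|v\|/a_i$. For $i\le r-k$ we have $1/a_i\ll a_{k+1}$, which proves (1) for these indices. For $i>r-k$ we have $h(v,e_i)=Q(v,e_i)=0$, so
$$\sum_{l>r-k}\frac{h(e_i,e_l)}{a_i^2}v_l=-\sum_{l\le r-k}\frac{h(e_i,e_l)}{a_i^2}v_l.$$
By (F4b), all coefficients are bounded and the determinant on the left is $\asymp1$. Cramer's rule completes the proof of (1).

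For (2), let $v_j$ be the first nonzero coordinate. Since $|v_j|\ge1$, we have $a_j\ll R$. Apply (1) with $k=\min(j-1,w)$. ∎

Given $L\ge2$, divide $\mathcal P$ into *cells* by requiring each $a_i$, truncated to $[1/L,L]$, to lie in a given dyadic interval. There are $O((\log L)^r)$ cells. For $R\le L$, each $b_i(z,R)$ is constant on a cell up to a factor $2$. Lemma 3.1 gives
$$\#\{v\in V_{\mathbb Z}:Q(v)\le R^2,\ v\in V^+(z)\text{ for some }z\text{ in a given cell}\}\ll R^r.\tag{2}$$

**Proof of Theorem 5.** Apply (2) with $R=\sqrt L$ and sum over cells. For each $v$, the set $\{z\in\mathcal P:C_zv=v\}$ has $O(1)$ connected components by o-minimality. ∎

The following covering lemma is standard; compare [YC] and [BW].

**Lemma 3.2.** *Let $A\subset\mathbb R^N$ belong to a fixed definable family, with $\dim A<N$. Let $\ell_i>0$ and $0<\eta\le1$. Consider the points $u$ with $|u_i|\ll\ell_i$ for which some $u'\in A$ satisfies $|u_i-u_i'|\ll\eta\ell_i$ for all $i$. They can be covered by $O(\eta^{1-N})$ boxes with sides $\eta\ell_i$. If every $\eta\ell_i\gg1$, they include $O(\eta\prod\ell_i)$ integer points.*

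*Proof.* Rescale so that $\ell_i=1$. Take a grid of mesh $\eta$ with no vertex in $A$. It suffices to count the closed cubes in a bounded region that meet $A$.

In such a cube, choose a face of least dimension $f\ge1$ that meets $A$. The intersection of $A$ with the affine span of this face has a connected component inside the open face. There are $O(\eta^{f-N})$ possible affine spans, and each meets $A$ in $O(1)$ components. Each face belongs to at most $2^N$ cubes. Summing over $f\ge1$ proves the lemma. ∎

From now on the weight is two. Let $\mathfrak F_0\subset\mathfrak F$ be the set where some $x_j$ vanishes. It has real dimension $2d-1$. The next lemma says that a Hodge class far out in the cusp is close to a Hodge class over $\mathfrak F_0$ with *exactly* the same leading coordinates.

**Lemma 3.3.** *Let $0\le k\le w$.*

1. *For every $z\in\mathfrak F$, the map $V^+(z)\to\mathbb R^k$, $v\mapsto(v_1,\dots,v_k)$, is onto.*
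2. *For $z\in\mathcal P$ there are $z'\in\mathfrak F_0$ and a linear map $\tau:V^+(z)\to V^+(z')$ that preserves the first $k$ coordinates, with $\|\cdot\|_{z'}\asymp\|\cdot\|_z$ and $\|\tau v-v\|_z\ll\|v\|_z/y(z)$.*
3. *If $\|v\|_z\ll R$ and $1\le Y\le\min(y(z),R)$, then $|(\tau v-v)_i|\ll b_i/Y$ for all $i$.*

*Proof.* Let $I=\langle e_{r-k+1},\dots,e_r\rangle$. It is isotropic, and its $Q$-orthogonal is $I^\perp=\{v_1=\dots=v_k=0\}$. Part (1) follows from $I\cap V^-(z)=0$.

Write $y=y(z)=y_l$, and obtain $z'$ by replacing $x_l$ with $0$. Integrating (F2) along this segment shows that the two Hodge norms are comparable and that $\|C_{z'}-C_z\|\ll1/y$.

Take positive and negative parts at $z'$. Every $u\in V^-(z')$ is uniquely $e^-+u_0$, with $e\in I$ and $u_0\in V^-(z')$ orthogonal to $I^-$. Put $\widetilde u=e+u_0$. Then $\widetilde u\in I^\perp$ and $\widetilde u^{\,-}=u$. Since $\|e^+\|=\|e^-\|$, we have $\|\widetilde u\|\le\sqrt2\,\|u\|$. The map $\tau v=v-\widetilde{v^-}$ satisfies (2).

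For (3), we have $|(\tau v-v)_i|\ll R/(ya_i)$. If $a_i\ge1/R$, this is at most $b_i/y$. If $a_i<1/R$, then $ya_i\gg1$ by (F3), so it is $\ll R=b_i/R$. ∎

The last step uses weight two essentially, as §8 shows.

**Proposition 3.4.** *Let $d\le\rho q$ and $1\le Y\le R_1,\dots,R_\rho\le L$. Fix a cell. The number of integral tuples $(v^1,\dots,v^\rho)$ with $Q(v^m)\le R_m^2$ that lie in $V^+(z)^\rho$ for some $z$ in the cell with $y(z)\ge Y$ is*
$$O\big((R_1\cdots R_\rho)^r/Y\big).$$

*Proof.* Fix the first $w$ coordinates of each $v^m$. By Lemma 3.1 there are $O(\prod_m\prod_{i\le w}b_i(z,R_m))$ choices. The remaining coordinates range over $\mathbb R^N$, where $N=\rho(r-w)$.

Let $A\subset\mathbb R^N$ consist of the tuples with these first coordinates that lie in $V^+(z')^\rho$ for some $z'\in\mathfrak F_0$. By Lemma 3.3(1),
$$\dim A\le2d-1+\rho(p-w)\le N-1.$$
By Lemmas 3.1(2) and 3.3(3), our tuples satisfy the hypotheses of Lemma 3.2 with sides $b_i(z,R_m)$ for $i>w$, and $\eta=1/Y$. These sides are $\gg R_m\ge Y$. So there are $O(Y^{-1}\prod_m\prod_{i>w}b_i(z,R_m))$ possibilities for the remaining coordinates. Multiplying the two bounds gives the result. ∎

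## 4. The average number of zeros

On a simply connected open set, a tuple $\mathbf v\in V_{\mathbb R}^\rho$ defines a holomorphic section of $(V_{\mathbb C}/F^1)^\rho$. This section vanishes exactly where $\mathbf v\in V^+(z)^\rho$. Let $Z^0(\mathbf v)$ be the set of zeros at which its derivative is onto.

Let $d\mathbf v$ be the Lebesgue measure of the Hodge norm. It does not depend on $z$, and $V_{\mathbb Z}^\rho$ has covolume $\Delta^{\rho/2}$. Gram matrices in $V_{\mathbb R}$ are taken with respect to $Q$.

The next lemma is the pull-push formula of [TT] with an explicit constant. We compute it by a Gaussian integral, as in [AD].

**Lemma 4.1.** *Let $\varphi\ge0$ be a measurable function supported on positive definite matrices. Let $B$ be a measurable subset of the chart, and $\alpha$ a strongly positive form of bidegree $(d-\rho q,d-\rho q)$. Then*
$$\int_{V_{\mathbb R}^\rho}\varphi(\operatorname{Gram}\mathbf v)\Big(\int_{Z^0(\mathbf v)\cap B}\alpha\Big)d\mathbf v=\int_{(\mathbb R^r)^\rho}\varphi(\operatorname{Gram}\mathbf u)\,d\mathbf u\cdot\int_B\gamma^\rho\wedge\alpha.$$

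*Proof.* Let $(\theta_{ac})$ be the matrix of $\theta:H^{1,1}\to H^{0,2}\otimes\Omega^1$ in a real orthonormal basis of $H^{1,1}$ and a unitary basis of $H^{0,2}$. For $v\in V^+$ with coordinates $\xi_c$, put
$$\beta_a=\sum_c\theta_{ac}\xi_c,\qquad\Omega(v)=\bigwedge_{a=1}^q i\,\beta_a\wedge\overline\beta_a,\qquad\Omega(\mathbf v)=\bigwedge_m\Omega(v^m).$$
On the manifold $\{(z,v):v\in V^+(z)\}$, the $V^-$-component of $dv$ is $\theta v+\overline{\theta v}$. So the volume form of $V_{\mathbb R}$ pulls back to the volume form of $V^+$ times $\Omega(v)$. By the coarea formula, the left side equals $\int_B\Theta_\varphi\wedge\alpha$, where
$$\Theta_\varphi=\int_{(V^+)^\rho}\varphi(\operatorname{Gram}\mathbf v)\,\Omega(\mathbf v)\,d\mathbf v.$$

For $g\in GL_\rho(\mathbb R)$ we have $\Omega(\mathbf vg)=(\det g)^{2q}\Omega(\mathbf v)$. So the $O(p)$-average of $\Omega(\mathbf v)$ is $(\det\operatorname{Gram}\mathbf v)^q$ times a fixed form. For $N\ge\rho$, the Gram map sends Lebesgue measure on $(\mathbb R^N)^\rho$ to a multiple of $(\det G)^{(N-\rho-1)/2}dG$. Since $r=p+2q$, it follows that
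$$\Theta_\varphi=\Theta\cdot\int_{(\mathbb R^r)^\rho}\varphi(\operatorname{Gram}\mathbf u)\,d\mathbf u$$
with $\Theta$ independent of $\varphi$.

Taking $\varphi(G)=e^{-\pi\operatorname{tr}G}$ gives $\Theta=\big(\int_{V^+}e^{-\pi\|v\|^2}\Omega(v)\,dv\big)^\rho$. We evaluate this by Wick's formula. The pairings $\sum_c\theta_{ac}\wedge\theta_{bc}$ vanish because $\theta\wedge\theta=0$. The remaining pairings sum to
$$\det\Big(\frac i{2\pi}\sum_c\theta_{ac}\wedge\overline\theta_{bc}\Big),$$
which is $\gamma$ by Griffiths' curvature formula. ∎

Suppose $d=\rho q$. For $1\le Y\le\infty$ put $\mathcal P_Y=\mathcal P\cap\{y(z)\le Y\}$. Let $\mu_Y(\mathbf v)$ be the sum of the multiplicities of the isolated zeros of $\mathbf v$ that lie in $\mathcal P_Y$. Let $\mu_Y^0(\mathbf v)=\#(Z^0(\mathbf v)\cap\mathcal P_Y)$.

**Lemma 4.2.** *The functions $\mu_Y^0\le\mu_Y$ are bounded independently of $Y$. They are equal and locally constant outside a closed definable cone of dimension less than $\rho r$.*

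*Proof.* By o-minimality, $\mu_Y^0$ is definable and $\#(Z^0(\mathbf v)\cap\mathfrak F^+)$ is bounded by a constant $K$. The degenerate zeros are the critical points of the projection from $\{(z,\mathbf v):\mathbf v\in V^+(z)^\rho\}$ to $V_{\mathbb R}^\rho$. By Sard's theorem, the critical values form a definable null set.

Perturb any $\mathbf v$ to a regular value. Each isolated zero of multiplicity $m$ splits into $m$ simple zeros, so $\mu_Y\le K$. For the exceptional cone, take the closure of the critical values together with the boundaries of the level sets of $\mu_Y^0$. ∎

This perturbation and Lemma 4.1 also show that $\int_S\gamma^\rho>0$ as soon as one isolated pair $(s,\Lambda)$ exists.

## 5. Proof of Theorem 1

Define $Z^*_\rho(L)$ like $Z_\rho(L)$, but allow imprimitive lattices. Let $N(L)$ be its degree on $\mathcal P$.

We recall Minkowski's reduction theory. The cone $\mathcal M$ is semialgebraic. A matrix $G\in\mathcal M$ has nondecreasing diagonal and satisfies $|2G_{1m}|\le G_{11}$ for $m>1$ and $\prod G_{mm}\ll\det G$. Every lattice has at least two reduced bases, and exactly two if one of them has Gram matrix in the interior of $\mathcal M$.

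Let $\mathcal R=\{\mathbf v:\operatorname{Gram}\mathbf v\in\mathcal M,\ \det\operatorname{Gram}\mathbf v\le L\}$, with interior $\mathcal R^\circ$. Then
$$\tfrac12\sum_{\mathbf v\in V_{\mathbb Z}^\rho\cap\mathcal R^\circ}\mu_\infty^0(\mathbf v)\ \le\ N(L)\ \le\ \tfrac12\sum_{\mathbf v\in V_{\mathbb Z}^\rho\cap\mathcal R}\mu_\infty(\mathbf v).\tag{3}$$
The count without multiplicities lies between the same bounds. We estimate both sums at once. Put
$$R=\sqrt L,\qquad Y=R^{1/(3\rho)},$$
and call a quantity *negligible* if it is $O(R^rY^{-1}(\log L)^{O(1)})$.

The *shape* of $\mathbf v\in\mathcal R$ is the sequence of powers of two $R_1\le\dots\le R_\rho$ with $R_m/2<Q(v^m)^{1/2}\le R_m$. The product $P=\prod R_m$ is $\ll R$. Integral tuples have $O((\log L)^\rho)$ shapes.

**Step 1: a short first vector.** For a fixed shape, the number of integral $\mathbf v\in\mathcal R$ that are Hodge somewhere on $\mathcal P$ is
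$$\ll P^r(R_1/R_\rho)(\log L)^r.$$
For $\rho=1$ this is (2). For $\rho>1$, replace $v^\rho$ by $v^\rho+tv^1$ for each integer $0\le t\le R_\rho/R_1$. The new tuples are Hodge at the same point and have norms at most $2R_m$. Each arises at most twice, since $|2G_{1\rho}|\le G_{11}$. Now apply (2) on each cell.

Since $R_\rho\ge P^{1/\rho}$, we have $P^rR_1/R_\rho\ll R^rY^{-3}R_1$. So the tuples with $Q(v^1)<Y^4$ contribute negligibly to (3). Let $\mathcal R'=\mathcal R\cap\{Q(v^1)\ge Y^4\}$.

**Step 2: the cusp.** On $\mathcal R'$ all $R_m\ge Y^2$. By Proposition 3.4 and the boundedness of $\mu_\infty$, replacing $\mu_\infty,\mu_\infty^0$ by $\mu_Y,\mu_Y^0$ makes a negligible change.

**Step 3: sums and integrals.** On $\mathcal P_Y$ we have $1/Y\ll a_i\ll Y$ by (F3). So the support of $\mu_Y1_{\mathcal R'}$ is covered by $(\log L)^{O(1)}$ boxes. Each has sides $\asymp R_m/a_i\gg Y$ and volume $O(R^r)$.

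By Lemma 4.2, both summands are bounded. They agree and are locally constant outside a closed definable set $A$ of dimension less than $\rho r$. Only fundamental parallelepipeds of $V_{\mathbb Z}^\rho$ that meet both $A$ and one of the boxes contribute to the difference between a sum and the corresponding integral. Their number is negligible by Lemma 3.2 with $\eta=1/Y$.

By Lemma 4.1, both bounds in (3) therefore equal, up to a negligible error,
$$\frac{\operatorname{vol}\{\mathbf u\in(\mathbb R^r)^\rho:G\in\mathcal M,\ \det G\le L,\ G_{11}\ge Y^4\}}{2\Delta^{\rho/2}}\int_{\mathcal P_Y}\gamma^\rho,\qquad G=\operatorname{Gram}\mathbf u.$$
The reduced Euclidean tuples of a given shape have volume $\ll P^rR_1/R_\rho\ll R^rY^{-3}R_1$. Summing over shapes, now including negative powers of two, shows that dropping the condition $G_{11}\ge Y^4$ is negligible. By (1), so is replacing $\mathcal P_Y$ by $\mathcal P$. Summing over pieces gives
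$$\deg Z^*_\rho(L)=\kappa_\rho^*L^{r/2}\int_S\gamma^\rho+O(L^{r/2-1/(7\rho)}).\tag{4}$$

**Step 4: primitive lattices.** A lattice and its saturation define the same local scheme. Hence $Z^*_\rho(L)=\sum_kc(k)Z_\rho(L/k^2)$, where $c(k)$ counts the sublattices of index $k$ in $\mathbb Z^\rho$. We have
$$\sum_k c(k)k^{-s}=\zeta(s)\cdots\zeta(s-\rho+1).$$
The inverse Dirichlet series converges absolutely for $s>\rho$, and $r\ge\rho+2$. Dirichlet inversion in (4) proves Theorem 1. ∎

## 6. Proof of Theorem 2

Assume $p>2q$. Then $r\ge5$, so $w\ge1$ by Meyer's theorem. Also $w\le2q<p$. Put $R=\sqrt n$ and use the cells for $L=n$. Let $\sigma(t)=\sum_{f\mid t}f^{-1/2}$, summed over positive divisors.

**Lemma 6.1.** *Let $Q'$ be a fixed nondegenerate integral quadratic form in $N=r-2$ variables. Let $t\ge1$ and $c$ be integers. A box with sides $\ell_i\gg t^{1-1/(2r)}$ contains $O(\sigma(t)t^{-1}\prod\ell_i)$ integer solutions of $Q'(u)\equiv c\pmod t$.*

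*Proof.* Majorize the indicator of the box by a product $W\ge0$ of Fejér kernels, with $\widehat W$ supported in $|\xi_i|\le1/\ell_i$ and $|\widehat W|\ll\prod\ell_i$. Detect the congruence by additive characters and apply Poisson summation. The count is
$$\ll\frac{\prod\ell_i}{t^{N+1}}\sum_{\substack{k\in\mathbb Z^N\\|k|\ll t^{1/(2r)}}}\ \sum_{a\bmod t}\Big|\sum_{u\bmod t}e^{2\pi i(aQ'(u)+k\cdot u)/t}\Big|.$$
Put $g=\gcd(a,t)$ and $f=t/g$. The inner Gauss sum vanishes unless $g\mid k$, and it is always $O(t^Nf^{-N/2})$. At most $f$ values of $a$ give a particular $f$. Since $N\ge3$, the count is
$$\ll t^{-1}\prod\ell_i\cdot\sum_k\sum_{g\mid t,\ g\mid k}(t/g)^{-1/2}.$$
The term $k=0$ of the double sum is $\sigma(t)$. In the other terms $g\ll t^{1/(2r)}$, so they total $O(t^{(N+3/2)/(2r)-1/2})=O(1)$. ∎

**Lemma 6.2.** *Let $d\le q$ and $1\le k\le w$, and fix a nonzero $c\in\mathbb Z^k$. There is a definable set $A\subset\{v:(v_1,\dots,v_k)=c\}$ with $\dim A\le r-k-2$ and the following property. Let $z\in\mathcal P$, and let $v\in V^+(z)$ have first coordinates $c$ and $Q(v)=n$. If $Y$ exceeds a fixed constant and $Y\le\min(y(z),R)$, then some $v'\in A$ satisfies $|v_i-v_i'|\ll b_iY^{-1/2}$ for all $i$.*

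*Proof.* For $z'\in\mathfrak F_0$, the vectors of $V^+(z')$ with first coordinates $c$ form an affine space of dimension $p-k\ge1$. On this space, $Q$ is a constant plus the squared distance from a centre. Let $\Sigma(z')$ be the subset where $|Q-n|$ is minimal. It is a sphere or a point. So $A=\bigcup_{z'}\Sigma(z')$ has dimension at most $(2q-1)+(p-k-1)=r-k-2$.

Take $z'$ and $\tau$ from Lemma 3.3, and put $y=y(z)$. Then $Q(\tau v)=n+O(R^2/y)$, so $\tau v$ is within Hodge distance $O(R/\sqrt y)$ of some $v'\in\Sigma(z')$. Since $y$ is large, $\tau$ is an isomorphism with bounded inverse. Thus $v'=\tau(v+u)$, where
$$u\in V^+(z),\qquad u_1=\dots=u_k=0,\qquad\|u\|\ll R/\sqrt y.$$
Since $c\ne0$, we have $a_{k+1}\ll R$. Lemma 3.1(1) gives $|u_i|\ll b_i/\sqrt y$. Now apply Lemma 3.3(3) to $v+u$. ∎

**Proposition 6.3.** *Let $d\le q$. There is $\delta>0$ such that, for all sufficiently large $Y\le R$,*
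$$\#\{v\in V_{\mathbb Z}:Q(v)=n,\ v\in V^+(z)\text{ for some }z\in\mathcal P,\ y(z)\ge Y\}\ll R^{r-2}(Y^{-\delta}+R^{-\delta}).$$

*Proof.* It suffices to prove such a bound on each cell. Indeed, by (F3), a dyadic range $Y'\le y(z)<2Y'$ meets $O((\log Y')^r)$ cells, and the range $y(z)\ge R$ meets $O((\log R)^r)$ cells. Summing over these ranges only reduces $\delta$.

Fix a cell, and let $j$ be the first index with $v_j\ne0$.

*Case 1: $j>w$.* Lemma 3.1 gives $|v|\ll R$, and the equation becomes $Q_0=Mn$. If $Q_0$ has at least two variables, fix all but two of them. The divisor bound for anisotropic binary forms leaves $O(R^\varepsilon)$ solutions. The total is
$$\ll R^{w+\max(r-2w-2,0)+\varepsilon}\le R^{r-3+\varepsilon},$$
because $r\ge5$ and $1\le w<r/2$.

In the remaining cases $j\le w$. Then $a_j\ll R$, and the equation $Q(v)=n$ determines $v_{j'}$ from the other coordinates.

*Case 2: $b_j<R^{1/4}$.* Here $y(z)\gg a_j\gg R^{3/4}$. Fix the first $w$ coordinates, and apply Lemma 6.2 with $k=w$ and a parameter $\asymp R^{3/4}$ in place of $Y$. After we forget the coordinate $v_{j'}$, the image of $A$ still has positive codimension in $\mathbb R^{r-w-1}$. Lemma 3.2 with $\eta=R^{-3/8}$ gives a total
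$$\ll R^{-3/8}\prod_{i\ne j'}b_i\ll R^{r-2-3/8}\,b_j\ll R^{r-2-1/8}.$$

*Case 3: $b_j\ge R^{1/4}$ and $j\ge2$.* By Lemma 3.1(1), each of the last $j-1$ coordinates is $O(Ra_j)=O(R^2/b_j)$. Put $u=(v_i)_{j<i<j'}$, which has $O(R^{r-2j})$ possible values. The equation reads
$$v_jv_{j'}=Mn-Q'(u).$$
If the right side is nonzero, there are $O(R^\varepsilon)$ choices of $(v_j,v_{j'})$. By Lemma 3.2 with $\eta=1/b_j$, it vanishes for $O(R^{r-2j}/b_j)$ values of $u$. In that event $v_{j'}=0$, and $v_j$ has $O(b_j)$ values. The total is
$$\ll R^{r-2j+\varepsilon}(R^2/b_j)^{j-1}\ll R^{r-2-1/4+\varepsilon}.$$

*Case 4: $b_1\ge R^{1/4}$ and $j=1$.* Fix $t=v_1$, so that $0<|t|\ll b_1$, and put $u=(v_2,\dots,v_{r-1})$. Then $tv_r=Mn-Q'(u)$, so $Q'(u)\equiv Mn\pmod t$.

By Lemma 3.2, the relevant $u$ are covered by $O(\eta^{3-r})$ boxes with sides $\eta b_i$, for either of the following values of $\eta$:

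- $\eta=\eta_0:=\max(Y^{-1/2},b_1^{-1/(2r)})$. This follows from Lemma 6.2 with $k=1$, after forgetting $v_r$.
- $\eta=\min(1,|t|/b_1)$. Indeed, $|Mn-Q'(u)|\ll|t|b_r\ll R^2|t|/b_1$. If $\eta$ is small, scaling $u$ by $1+O(\eta)$ puts it on the quadric $Q'=Mn$. Otherwise the covering is trivial.

In both cases the sides are $\gg|t|^{1-1/(2r)}$, so Lemma 6.1 applies. Since $\prod_{1<i<r}b_i\asymp R^{r-2}$, the total is
$$\ll R^{r-2}\sum_{1\le t\ll b_1}\min\Big(\eta_0,\frac t{b_1}\Big)\frac{\sigma(t)}t\ \le\ R^{r-2}\Big(\frac{\eta_0}{b_1}\Big)^{1/2}\sum_{1\le t\ll b_1}\frac{\sigma(t)}{\sqrt t}\ \ll\ R^{r-2}\eta_0^{1/2}.$$
The last step uses $\sum_{t\le B}\sigma(t)t^{-1/2}\ll B^{1/2}\sum_ff^{-3/2}$. This completes the four cases. ∎

We now finish the proof of Theorem 2. For $r\ge5$ and a smooth compactly supported function $f$, the circle method gives [HB, Theorem 4]
$$\sum_{v\in V_{\mathbb Z},\ Q(v)=n}f(v/\sqrt n)=\frac{\mathfrak S(n)n^{r/2-1}}{\sqrt\Delta}\lim_{\varepsilon\to0}\frac1\varepsilon\int_{1\le Q\le1+\varepsilon}f\,dv+o(n^{r/2-1}).\tag{5}$$
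Fix $Y$. On the quadric $Q=1$, the functions $\mu_Y$ and $\mu_Y^0$ are bounded, compactly supported, and continuous outside a closed null set. So (5) applies to them by approximation from above and below. By Lemma 4.1, either sum equals
$$\lambda(n)\int_{\mathcal P_Y}\gamma+o(n^{r/2-1}).$$
By Proposition 6.3 and Lemma 4.2, the rest of $\mathcal P$ contributes $O(n^{r/2-1}(Y^{-\delta}+R^{-\delta}))$. Let $n\to\infty$ and then $Y\to\infty$, using (1), and sum over pieces. ∎

## 7. Higher-dimensional bases

Let $X$ and $D$ be as in Theorem 3.

**Proposition 7.1 (Lu–Douglas).** *The form $\gamma^\rho$ is integrable on $X$, and $\int_S\gamma^\rho\wedge\alpha=\int_Xc_q(\overline F{}^2)^\rho\wedge\alpha$ for every smooth closed form $\alpha$ on $X$.*

This is stated in [LD] for geometric families. We recall why the argument applies to any $\mathbb V$.

*Proof.* Call an endomorphism-valued form *bounded* if it is bounded for the Poincaré metric on $S$ and the Hodge norm. The curvature $R^h$ of the Chern connection $\nabla^h$ of $F^2$ is bounded by (F2). This gives integrability.

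The nilpotent orbit theorem provides local holomorphic frames of $\overline F{}^2$ in which the connection form of $\nabla^h$ is bounded ([CKS, (5.22)]; see [LD, §4]). Let $\nabla_a$ be the flat connections defined by finitely many such frames covering $X$. Then $B_a=\nabla_a-\nabla^h$ is bounded, and so is $\nabla^hB_a=-R^h-B_a\wedge B_a$.

For a partition of unity $\psi_a$, put $B=\sum\psi_aB_a$. The connection $\nabla^0=\nabla^h+B$ is smooth on $X$, and both $B$ and $\nabla^hB$ are bounded. The transgression formula therefore gives $\gamma^\rho-c_q(\nabla^0)^\rho=dT$ with $T$ Poincaré bounded.

The Poincaré metric is complete and has finite volume. Stokes' theorem, with exhausting cut-off functions of bounded gradient, gives $\int_SdT\wedge\alpha=0$. ∎

**Proof of Theorem 3.** Let $H$ be very ample, and let $\omega\in c_1(H)$ be a Kähler form. Choose a very general complete intersection $X'\subset X$ of dimension $\rho q$, cut out by members of $|H|$.

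The loci have countably many components in all. So $X'$ meets the closure of every component of codimension $\rho q$ transversally, at general points. Components of smaller codimension produce no isolated points on $X'$. Hence, for all $L$, the number $\overline{Z^*_\rho(L)}\cdot H^{d-\rho q}$ is the degree of the corresponding cycle for the restriction of $\mathbb V$ to $S\cap X'$.

Put $T_L=L^{-r/2}[\overline{Z_\rho^*(L)}]$. By (4) and Proposition 7.1, applied on $X'$ and on $X$,
$$\langle T_L,\omega^{d-\rho q}\rangle\longrightarrow\kappa_\rho^*\int_S\gamma^\rho\wedge\omega^{d-\rho q}.\tag{6}$$

Let $\alpha$ be a strongly positive test form supported in a small ball of $S$. By the implicit function theorem, $\mathbf v\mapsto\int_{Z^0(\mathbf v)}\alpha$ is lower semicontinuous. It is also nonnegative and invariant under scaling. Sum it over the integral points of $\mathcal R^\circ$. Approximation from below by continuous compactly supported functions, together with Lemma 4.1, gives
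$$\liminf_{L\to\infty}\langle T_L,\alpha\rangle\ge\kappa_\rho^*\int_S\gamma^\rho\wedge\alpha.$$

The form $\gamma^\rho$ puts no mass on $D$. So for every weak limit $T_\infty$ of the $T_L$, the current $T_\infty-\kappa^*_\rho\gamma^\rho$ is positive on $X$. By (6) its mass is zero, so it vanishes. Thus $T_L\to\kappa_\rho^*\gamma^\rho$.

The masses are uniformly bounded, so the Dirichlet inversion of §5 applies to these currents and gives the statement for $Z_\rho(L)$. Proposition 7.1 identifies the limiting class. The proof for $Z(n)$ is the same, using Theorem 2 for the mass and (5) for the lower bound. ∎

**Proof of Corollary 4.** Here $r=m^3-4m^2+6m-3$ and $q=\binom{m-1}3$, so $p-2q=(m^3-4m+3)/3>0$. Apply Theorem 2 to a very general linear system of dimension $q$. Components of codimension $q$ exist by [CHM], so $c_m=\int\gamma>0$ by the remark after Lemma 4.2.

For the last assertion, take a very general linear system of each dimension $d\le q$. By (5) and Proposition 6.3, only $O(n^{r/2-1})$ vectors of norm $n$ are Hodge somewhere on a given piece. Each has $O(1)$ isolated zeros there. This bounds the total degree of the components of codimension $d$. ∎

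## 8. Mass does escape in weight four

Proposition 3.4 has an evident analogue for self-dual classes of higher weight, when $2d=\dim V^-$. These are the flux vacua of [AD] and [BGST]. That analogue is false.

Take the fourth symmetric power of the standard variation over a modular curve. Then $r=5$ and $\dim V^-=2$. Identify classes with polynomials $W(T)$ of degree at most four. Self-duality at $z=x+iy$ means orthogonality to $H^{3,1}$, that is, $W'(z)+2iW(z)/y=0$. For a monic cubic this reads
$$W(x)=0,\qquad W'(x)=-y^2.$$
Let $W=T^3+aT^2-bT+c$, with integers $|a|\le R$, $R^2\le b\le2R^2$ and $|c|\le R^2/4$. For large $R$ there is a solution with $|x|<1/2$ and $y\asymp R$. The norm $Q(W)$ is a fixed multiple of $a^2+3b\asymp R^2$.

So $\asymp R^5$ self-dual classes of norm $O(R^2)$ occur at height $y\asymp R$. This is the same order as the count on a compact set.
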